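# Miller–Morita–Mumford classes on moduli spaces of stable varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend all Miller–Morita–Mumford classes to the moduli space of stable surfaces, answering a question of Donaldson, and show that the extended classes satisfy no universal relation. In every higher dimension the extension fails: the only Chern numbers that are constant on connected components of the moduli space are those given by the Hilbert polynomial.

**Contents.** 1 Introduction · 2 Preparations · 3 Classes for stable surfaces · 4 Classes in higher dimension

## 1 Introduction

In this article we study the Miller–Morita–Mumford classes at the boundary of the moduli space of stable varieties. For a smooth projective family $f\colon X\to S$ and a polynomial $P$ in the Chern classes, the class in question is
$$\kappa_P(f)=f_*P(T_{X/S})\in H^*(S,\mathbb Q).$$

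For curves these classes extend to the Deligne–Mumford compactification [Mum83]. Donaldson [Don20] proposed a similar enumerative theory for stable surfaces. It needs a virtual fundamental class, which is the subject of [Jia22, JT26], and an extension of the classes $\kappa_P$, which is recorded as a conjecture in [Jia26]. The moduli space is singular, and a stable surface need not be a local complete intersection, so there is no evident candidate for $c_2$.

Alexeev extended $\kappa_P$, in any dimension, when $P$ is a power of $c_1$ [Ale25, Ale26]. He also identified these classes with the leading coefficients of the Chern characters of the pluricanonical bundles. For divisor classes such expansions go back to Knudsen and Mumford [KM76].

We show that for surfaces the lower coefficients supply all the missing classes, and that the resulting classes are algebraically independent (Theorem 3.1). The construction is short, and most of our work goes into the converse: a polynomial gives extendable classes in every dimension only if it is a linear combination of the classes $c_1^j\,\mathrm{td}_i$ (Theorem 4.1). Every other Chern number takes different values on two smoothings of one variety with ample canonical bundle and Gorenstein canonical singularities. Thus Donaldson's question has a positive answer precisely in dimensions one and two. Table 1 collects the results.

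**Table 1: Which classes extend**

| fibre dimension $n$ | polynomial $P$ | extends | reference |
|---|---|---|---|
| $1$ | any | yes | [Mum83] |
| any | $c_1^j$ | yes | [Ale25, Ale26] |
| any | $c_1^j\,\mathrm{td}_i$ | yes | Proposition 3.2 |
| $2$ | any | yes | Theorem 3.1 |
| $\ge 3$ | degree $n$, outside the span of the $c_1^j\,\mathrm{td}_i$ | no | Theorem 4.1 |
| $\ge 4$ | $c_1^kc_n$, $k\ge 0$ | no | Corollary 4.8 |

Theorem 4.1 is a counterpart, for smoothings, of Totaro's theorem on Chern numbers and flops [Tot00]. We use cobordism as is done there and in [Kot12]. In dimension three our examples come from the two well-known smoothings of the cone over a sextic del Pezzo surface [Alt97], which were used for Fano varieties in [KP21]. To reach every dimension, we apply Altmann's construction to a Minkowski identity among the simplices of a periodic triangulation.

## 2 Preparations

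This section fixes the terminology and records the form of Riemann–Roch that we need. Schemes are quasi-projective over $\mathbb C$, and cohomology has rational coefficients.

### 2.1 Stable varieties

We follow [Kol23]. A *stable variety* is a connected projective scheme with semi-log-canonical singularities and ample canonical divisor. A *stable family* is a flat projective morphism $f\colon X\to S$ with stable fibres such that the reflexive powers $\omega_{X/S}^{[u]}$ are flat over $S$ and commute with base change. These sheaves are line bundles for sufficiently divisible $u$. The condition on them is automatic if the fibres are Gorenstein.

**Definition 2.1.** A *characteristic class* of degree $k$ for stable $n$-folds assigns to every stable family $X\to S$ of relative dimension $n$ an element of $H^{2k}(S)$, compatibly with base change.

For fixed dimension and volume, the moduli stack is the quotient of a quasi-projective scheme by a proper linearised action of a reductive group. It has a projective coarse moduli space $\overline{\mathfrak M}$. Evaluating a characteristic class on the quasi-projective approximations of the Borel construction [EG98] gives a class in $H^{2k}(\overline{\mathfrak M})$, from which it is recovered by pullback. So Definition 2.1 describes exactly the cohomology classes on the moduli spaces.

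### 2.2 The Todd class

Let $P\in\mathbb Q[c_1,c_2,\dots]$ be homogeneous of degree $m$, where $\deg c_i=i$.

**Definition 2.2.** The class $\kappa_P$ *extends in dimension $n$* if some characteristic class for stable $n$-folds agrees with $\kappa_P$ on all smooth stable families.

For a smooth projective morphism $f\colon X\to S$ over a possibly singular base, and a vector bundle $E$ on $X$, the Grothendieck–Riemann–Roch formula
$$\mathrm{ch}(Rf_*E)=f_*\big(\mathrm{ch}(E)\,\mathrm{td}(T_{X/S})\big)\tag{1}$$
holds in $H^*(S)$ [BFM75, Ch. IV]. We put
$$\mathcal R_m=\langle c_1^{m-i}\,\mathrm{td}_i\mid 0\le i\le m\rangle\subset\mathbb Q[c_1,c_2,\dots].$$
On $m$-folds, the corresponding Chern numbers are the linear combinations of the coefficients of the Hilbert polynomial $\chi(\omega^{\otimes u})$.

**Lemma 2.3.** *After setting $c_i=0$ for $i\geq3$, the classes $c_1^{m-2b}\,\mathrm{td}_{2b}$ with $0\le b\le m/2$ form a basis of the part of degree $m$ of $\mathbb Q[c_1,c_2]$. In particular $\dim\mathcal R_m\ge\lfloor m/2\rfloor+1$.*

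*Proof.* These classes are triangular with respect to the monomials $c_1^{m-2b}c_2^b$, so it suffices to show that $c_2^b$ occurs in $\mathrm{td}_{2b}$. For Chern roots $\pm\sqrt{-1}\,y$ we have $c_1=0$, $c_2=y^2$ and
$$\mathrm{td}=\Big(\frac{y/2}{\sin(y/2)}\Big)^2=\prod_{l\ge1}\Big(1-\frac{c_2}{4\pi^2l^2}\Big)^{-2}.$$
All coefficients of this series are positive. ∎

## 3 Classes for stable surfaces

**Theorem 3.1.**

1. *For every $P=c_1^ac_2^b$, the class $\kappa_P$ extends to a characteristic class $\bar\kappa_{a,b}$ for stable surfaces.*
2. *The classes $\bar\kappa_{a,b}$ with $a+2b\ge3$, as constructed below, are algebraically independent. More precisely, every non-zero rational polynomial in them is non-zero on some family of Gorenstein stable surfaces.*

We treat the two parts in turn.

### 3.1 Pluricanonical bundles: construction of the classes

Let $K(S)$ be the Grothendieck ring of vector bundles on $S$.

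**Proposition 3.2.** *For every stable family $f\colon X\to S$ there is a unique polynomial $V_f(u)$ with coefficients in $K(S)_{\mathbb Q}$ such that $V_f(u)=[Rf_*\omega_{X/S}^{[u]}]$ for all sufficiently divisible $u$. The expansion*
$$\mathrm{ch}_k V_f(u)=\sum_j\lambda_{j,k}(f)\,\frac{u^j}{j!}$$
*defines characteristic classes $\lambda_{j,k}$. If $f$ is smooth of relative dimension $n$, then*
$$\lambda_{j,k}(f)=(-1)^jf_*\big(c_1^j\,\mathrm{td}_{n+k-j}\big).\tag{2}$$
*Hence $\kappa_P$ extends in every dimension if $P\in\mathcal R_m$.*

*Proof.* The class of a globally generated line bundle is unipotent in $K(X)$, by the Koszul complex of a finite set of generating sections. Since $X$ is quasi-projective, every line bundle is a ratio of two such bundles, and so has unipotent class.

Choose $I>0$ such that $L=\omega_{X/S}^{[I]}$ is a line bundle. Then
$$[L^{\otimes v}]=\sum_i\binom vi([L]-1)^i$$
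is a polynomial in $v$. As $f$ is flat and projective, $Rf_*$ defines a homomorphism $K(X)\to K(S)$ which commutes with base change. Applying it and substituting $v=u/I$ gives $V_f$.

A polynomial is determined by infinitely many of its values. So $V_f$ is independent of $I$ and commutes with base change. For smooth $f$, formula (1) gives $\mathrm{ch}\,V_f(u)=f_*(e^{-uc_1}\mathrm{td})$, which is (2). ∎

*Proof of Theorem 3.1 (1).* We may assume that $m=a+2b\geq 2$. By Lemma 2.3 there are unique rational numbers $q_i$ such that
$$c_1^ac_2^b=\sum_i q_i\,c_1^{m-2i}\,\mathrm{td}_{2i}$$
for bundles of rank two. By (2), the class
$$\bar\kappa_{a,b}=(-1)^m\sum_iq_i\,\lambda_{m-2i,\,m-2}$$
has the required property. ∎

**Example 3.3.** The first classes of positive degree involving $c_2$ are
$$\bar\kappa_{1,1}=\lambda_{3,1}-12\lambda_{1,1},\qquad \bar\kappa_{2,1}=12\lambda_{2,2}-\lambda_{4,2},\qquad \bar\kappa_{0,2}=240\lambda_{0,2}-16\lambda_{2,2}+\tfrac53\lambda_{4,2}.$$

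**Remark 3.4.** A smooth family of minimal surfaces of general type has the same pluricanonical bundles as its family of canonical models. So $\bar\kappa_{a,b}$ also recovers the Miller–Morita–Mumford classes when the fibres contain $(-2)$-curves.

### 3.2 Gluing products of curves: independence

As in the work of Miller and Morita on curves, we deduce algebraic independence from linear independence and additivity. Here additivity comes from gluing.

Fix $g\ge2$ and $r\ge1$. For $i\in\mathbb Z/3r$, let $\pi_i\colon C_i\to S$ be a smooth family of curves of genus $g$ with a section $p_i$. Let $Y_i$ be the blow-up of $C_i\times_SC_{i+1}$ along $(p_i,p_{i+1})$, with exceptional divisor $E_i$. The strict transforms of $C_i\times p_{i+1}$ and $p_i\times C_{i+1}$ are disjoint, and we call their sum $D_i$. The bundle
$$\omega_{Y_i/S}(D_i)=\big(\omega_{C_i/S}(p_i)\boxtimes\omega_{C_{i+1}/S}(p_{i+1})\big)(-E_i)$$
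is relatively ample. Indeed, on a fibre its class is $(2g-2)F+(F-E_i)$, where $F$ is the pullback of the sum of the two fibre classes, and $F-E_i$ is nef and positive on $E_i$.

Glue $Y_{i-1}$ to $Y_i$ along their copies of $C_i$. The result is a family $f\colon X\to S$ of connected surfaces with double normal crossings. Its dualising sheaf restricts to $\omega_{Y_i/S}(D_i)$ on $Y_i$ (see [Kol13, Ch. 5]). So it is a family of Gorenstein stable surfaces.

**Lemma 3.5.** *Put $L_i=p_i^*\omega_{C_i/S}$, $A_i=[R\pi_{i*}\omega_{C_i/S}^{\otimes u}]$ and $J_i=\sum_{0\le a<u}L_i^a$. Then, for $u\ge1$,*
$$V_f(u)=\sum_i\Big((A_i+J_i)(A_{i+1}+J_{i+1})-\sum_{\substack{a,b\ge0\\a+b<u}}L_i^aL_{i+1}^b-A_i\Big).\tag{3}$$

*Proof.* We use the normalisation sequence
$$0\to\omega_{X/S}^{\otimes u}\to\bigoplus_i\omega_{Y_i/S}(D_i)^{\otimes u}\to\bigoplus_i\omega_{C_i/S}^{\otimes u}\to0.$$
Filtering by pole order shows that the direct image of $\omega_{C_i/S}(p_i)^{\otimes u}$ has class $A_i+J_i$. The derived direct image of $\mathcal O(-uE_i)$ under the blow-up is the $u$-th power of the ideal of the centre. This gives the middle term of (3), because $\omega_{C_i/S}(p_i)$ is trivial along $p_i$. ∎

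Let $\mathcal M$ be the moduli space of pointed curves of genus $g$ with a level three structure. It carries the classes $\psi=c_1(L)$ and $\kappa_a=\pi_*(c_1(\omega)^{a+1})$. In any fixed range of degrees, $\psi,\kappa_1,\kappa_2,\dots$ satisfy no polynomial relation once $g$ is large [Mil86, Mor87, Loo96]. In terms of the Bernoulli polynomials, (1) reads
$$\mathrm{ch}_kA_i=\frac{B_{k+1}(u)}{(k+1)!}\,\kappa_k.$$

Now let $C_i$ be constant when $3\mid i$, and let the other curves vary independently, so that $S=(\mathcal M^2)^r$. Grouping the terms of (3) in threes gives
$$\mathrm{ch}_kV_f(u)=\sum_{l=1}^r\mathrm{pr}_l^*\,\varphi_k(u).\tag{4}$$
Here $\varphi_k$ is a polynomial in $u$ and in the classes $\psi',\kappa_a',\psi'',\kappa_a''$ ($a\geq1$) of two adjacent varying curves. We regard these classes as indeterminates.

**Lemma 3.6.** *Let $k\ge1$ and $m=k+2$. For all but at most one $g$, the coefficients of $u^m,u^{m-2},\dots$ in $\varphi_k$ are linearly independent.*

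*Proof.* Let $\ell$ be a non-zero linear combination of the functionals that extract these coefficients, and suppose that $\ell(\varphi_k)=0$. For Chern roots $-x,-y$, the part of degree $m$ of $e^{-uc_1}\mathrm{td}$ is
$$\sum_i\frac{B_i(u)B_{m-i}(u)}{i!\,(m-i)!}\,x^iy^{m-i}.$$
So, by Lemma 2.3, $\ell$ is determined by the numbers $\ell(B_iB_{m-i})$ for $0\le i\le m$.

By (3), the coefficient of $\kappa_a'\kappa''_{k-a}$ in $\varphi_k$ is a non-zero multiple of $B_{a+1}B_{m-a-1}$ for $0<a<k$. The coefficient of $\kappa'_k$ is
$$\frac{(2g-1)(2u-1)B_{m-1}(u)}{(m-1)!},$$
a non-zero multiple of $B_1B_{m-1}$. Hence $\ell(B_iB_{m-i})=0$ for $0<i<m$. After scaling we have $\ell(B_m)=1$, and then $\ell$ does not depend on $g$.

Put $S_j(u)=\sum_{0\le a<u}a^j$. The coefficient of $(\psi')^k/k!$ in $\varphi_k$ is
$$2\Big(\big((g-1)(2u-1)+u\big)S_k-(uS_k-S_{k+1})\Big)=2(g-1)(2u-1)S_k+2S_{k+1}.$$
It remains to show that $\ell(S_{k+1})\neq0$, since then $\ell$ kills this expression for at most one $g$.

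We have $mS_{k+1}=B_m(u)-B_m(0)$. If $m$ is odd, then $B_m(0)=0$ and we are done. If $m$ is even, multiply the generating function $xe^{ux}/(e^x-1)$ by its value at $-x$. This gives Euler's identity
$$\sum_i(-1)^i\binom miB_i(u)B_{m-i}(u)=(1-m)B_m(0).$$
Applying $\ell$, we find $\ell(mS_{k+1})=1+2/(m-1)\neq0$. ∎

*Proof of Theorem 3.1 (2).* Let $\Phi$ be a non-zero polynomial in the classes $\bar\kappa_{a,b}$ of degree between $1$ and $k_0$, and let $r$ be the number of these classes. In degree $k$ they are related to $\lambda_{k+2,k},\lambda_{k,k},\dots$ by an invertible linear substitution. By (4), their values on $f$ are therefore the components of
$$\varphi(z_1)+\dots+\varphi(z_r),\tag{5}$$
where $z_l$ denotes the indeterminates of the $l$-th factor $\mathcal M^2$, and $\varphi$ is a polynomial map to $\mathbb A^r$ with $\varphi(0)=0$.

For large $g$ the components of $\varphi$ are linearly independent, by Lemma 3.6 and homogeneity. So no non-trivial combination of them is constant, and the images of the differentials of $\varphi$ at $r$ suitable points span $\mathbb C^r$. Thus the map (5) is dominant. Substituting it into $\Phi$ gives a non-zero polynomial whose degree is bounded independently of $g$. By the Künneth formula it is non-zero in $H^*(S)$ for large $g$. ∎

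## 4 Classes in higher dimension

By a *smoothing* of a stable variety $X_0$ we mean a smooth fibre of a stable family over a smooth connected curve which also has $X_0$ as a fibre.

**Theorem 4.1.** *For a homogeneous polynomial $P\in\mathbb Q[c_1,c_2,\dots]$ of degree $m\geq 1$, the following are equivalent.*

1. *$P\in\mathcal R_m$.*
2. *The class $\kappa_P$ extends in every dimension.*
3. *The Chern number $\int P$ agrees on any two smooth $m$-folds in the same connected component of the moduli space of stable varieties.*
4. *The Chern number $\int P$ agrees on any two smoothings of any stable $m$-fold with Gorenstein canonical singularities.*

The essential step concerns the Milnor number $s_n(X)=\int_X n!\,\mathrm{ch}_n(T_X)$.

**Proposition 4.2.** *For every $n\ge3$ there is a stable $n$-fold $X_0$ with Gorenstein canonical singularities which has two smoothings $X^+$ and $X^-$ with $s_n(X^+)\ne s_n(X^-)$.*

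We prove this in Sections 4.1–4.4. Throughout, $n\geq 3$, $d=n-1$ and $c=n^2$.

### 4.1 A Minkowski identity

Consider the dual lattices of rank $d$
$$N=\mathbb Z^n/\mathbb Z(1,\dots,1),\qquad M=\{\mu\in\mathbb Z^n\mid\textstyle\sum\mu_i=0\}.$$
The hyperplanes $x_i-x_j\in\mathbb Z$ cut $N_{\mathbb R}$ into the Coxeter triangulation. It is invariant under translation by its vertex set $N$. Its simplices are unimodular, that is, the edges at a vertex form part of a basis of $N$. The simplices containing $0$ fill the convex polytope $\Sigma=\{x\mid |x_i-x_j|\le1\text{ for all }i,j\}$. Its polar polytope is
$$\Sigma^\circ=\{\mu\in M_{\mathbb R}\mid\mu\le1\text{ on }\Sigma\}.$$

Let $\mathcal T$ be a set of representatives, up to translation, of the simplices of all dimensions. This finite set splits into the even-dimensional simplices $\mathcal T^+$ and the odd-dimensional simplices $\mathcal T^-$. For a vertex $v$ of a simplex $\sigma$ and an integer $a\ge0$, put
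$$C_{\sigma,v}(a)=\{\mu\in M\mid\langle\mu,w-v\rangle\le a\text{ for all vertices }w\text{ of }\sigma\}.$$
By unimodularity we can choose $\mu_{\sigma,v}\in M$ with $\langle\mu_{\sigma,v},w-v\rangle=1$ for all vertices $w\ne v$. Then
$$C_{\sigma,v}(a)=C_{\sigma,v}(0)+a\mu_{\sigma,v}.\tag{6}$$

**Lemma 4.3.**

1. *The representatives can be chosen so that the Minkowski sums $\sum_{\sigma\in\mathcal T^+}\sigma$ and $\sum_{\sigma\in\mathcal T^-}\sigma$ are the same polytope $Q$.*
2. *As functions on $M$,*
$$\sum_{\sigma\in\mathcal T}\sum_v(-1)^{\dim\sigma}\,\mathbf 1_{C_{\sigma,v}(a)}=(-1)^d\,\mathbf 1_{a\Sigma^\circ}.$$

*Proof.* We use the following observation twice. Let $K$ be a finite simplicial complex in a real vector space and $\ell$ an affine function. Then $|K|\cap\{\ell<0\}$ deformation retracts onto the full subcomplex on the vertices with $\ell<0$. To see this, shrink the other barycentric coordinates to zero.

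(1) Write $h_\sigma(\mu)=\max_{x\in\sigma}\langle\mu,x\rangle$ and $F=\sum_{\sigma\in\mathcal T}(-1)^{\dim\sigma}h_\sigma$. Fix $\mu_0\ne0$ in $M_{\mathbb R}$. Near $\mu_0$ we have $h_\sigma=h_\tau$, where $\tau$ is the face of $\sigma$ on which $\mu_0$ is maximal. Translating a simplex changes its support function by a linear function. So near $\mu_0$, up to a linear function,
$$F=\sum_\tau n_\tau h_\tau,\qquad n_\tau=\sum_\sigma(-1)^{\dim\sigma}.$$
Here $\tau$ runs over the elements of $\mathcal T$ on which $\mu_0$ is constant, and $\sigma$ runs over all simplices of the triangulation whose $\mu_0$-maximal face is $\tau$.

Project along $\tau$, taking its image as the origin. The link of $\tau$ becomes a polyhedral sphere which meets every ray from the origin once, and $\mu_0$ becomes a non-zero linear form. The simplices $\sigma$ correspond to the faces, including the empty one, of the full subcomplex on the vertices with $\mu_0<0$. By the observation, this subcomplex is homotopy equivalent to an open hemisphere. Hence $n_\tau=0$.

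So $F$ is locally linear on $M_{\mathbb R}\setminus\{0\}$, which is connected because $d\ge2$. Thus $F$ is linear, and it is integral on $M$. Translating the zero-dimensional element of $\mathcal T$, we achieve $F=0$.

(2) Via $(\sigma,v)\mapsto\sigma-v$, the pairs in the sum correspond to the simplices containing $0$. These in turn correspond to the faces, including the empty one, of the triangulated sphere $\partial\Sigma$. The left-hand side at $\mu$ is therefore $1-\chi(K_\mu)$, where $K_\mu$ is the full subcomplex on the vertices with $\mu<a+\frac12$.

If $\mu\in a\Sigma^\circ$, then $K_\mu$ is the whole $(d-1)$-sphere and we get $(-1)^d$. Otherwise the hyperplane $\mu=a+\frac12$ meets the interior of the convex body $\Sigma$. Then $\partial\Sigma\cap\{\mu<a+\frac12\}$ is an open disc and we get $0$. ∎

### 4.2 Two deformations of a variety with torus action

We apply the construction of Altmann [Alt95], in the global form of [IV12], to the two decompositions of $Q$. Choose distinct numbers $\alpha_\sigma\in\mathbb C$ for $\sigma\in\mathcal T$. On $\mathbb P^1\times\mathbb A^1$, with coordinates $x$ and $t$, let $D_\sigma=\{x=\alpha_\sigma t\}$ and put
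$$\mathcal A^\pm=\bigoplus_{\mu\in M}\mathcal O\Big(-\sum_{\sigma\in\mathcal T^\pm}h_\sigma(\mu)D_\sigma\Big)\chi^\mu,\qquad U^\pm=\operatorname{Spec}_{\mathbb P^1\times\mathbb A^1}\mathcal A^\pm.$$
The $\mathcal A^\pm$ are algebras because support functions are subadditive. They are of finite type because $M_{\mathbb R}$ is covered by finitely many rational polyhedral cones on which all $h_\sigma$ are linear. Both $U^\pm$ are flat over $\mathbb P^1\times\mathbb A^1$ and carry an action of $T=\operatorname{Spec}\mathbb C[M]$. By Lemma 4.3 (1) they have the same fibre $U_0$ over $t=0$.

To describe the fibres, attach to a lattice polytope $\Delta\subset N_{\mathbb R}$ the variety
$$U_\Delta=\operatorname{Spec}\mathbb C[x^j\chi^\mu\mid j\ge h_\Delta(\mu)].$$
This is the toric $n$-fold of the cone over $(-\Delta)\times\{1\}$, so it has Gorenstein canonical singularities. The variety $U_0$ equals $U_Q$ over $\mathbb A^1\subset\mathbb P^1$, and it is a trivial $T$-bundle over $\mathbb P^1\setminus\{0\}$.

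For $t\ne0$, the variety $U_t^\pm$ is a trivial $T$-bundle away from the distinct points $\alpha_\sigma t$. Over a neighbourhood of $\alpha_\sigma t$ it agrees with $U_\sigma$, after translating $x$. As $\sigma$ is unimodular, $U_\sigma$ is smooth and $\{x=0\}$ is a reduced simple normal crossing divisor. Its components are
$$E_{\sigma,v}=\operatorname{Spec}\mathbb C[C_{\sigma,v}(0)],$$
one for each vertex $v$. The monomial $x^j\chi^\mu$ vanishes to order $j-\langle\mu,v\rangle$ along $E_{\sigma,v}$. Hence $E_{\sigma,v}$ is cut out by
$$y_{\sigma,v}=x^{1+\langle\mu_{\sigma,v},v\rangle}\chi^{\mu_{\sigma,v}}.$$

In particular $U=U_t^\pm$ is smooth. Let $E$ be the sum of the $E_{\sigma,v}$ for $\sigma\in\mathcal T^\pm$. In the toric charts one sees that the vector fields of the action give an equivariant exact sequence
$$0\to\mathcal O_U^{\,d}\to T_U(-\log E)\to x^*T_{\mathbb P^1}\Big(-\sum_{\sigma\in\mathcal T^\pm}[\alpha_\sigma t]\Big)\to0.\tag{7}$$

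### 4.3 Passing to stable varieties

We form a projective quotient whose bad locus has large codimension and then cut it down. This device is taken from Kresch and Vistoli [KV04].

Adjoin variables $z_{ij}$ for $1\le i\le n$ and $0\le j\le n$. Grade $\mathcal A^\pm[z]$ by $\mathbb Z^n$, giving $\chi^\mu$ degree $-\mu$ and $z_{ij}$ the $i$-th unit vector as its degree. This defines an action of $G=(\mathbb C^*)^n$. Fix finitely many homogeneous local generators of the two algebras. Choose $\theta\in\mathbb Z_{>0}^n$ outside all proper subspaces spanned by some of their degrees, and put
$$W^\pm=\operatorname{Proj}\bigoplus_{l\ge0}\mathcal A^\pm[z]_{l\theta}.$$
The graded pieces are vector bundles, and the piece of degree zero is $\mathcal O$. So $W^\pm$ is flat and projective over $\mathbb P^1\times\mathbb A^1$. The two families have the same fibre $W_0$ over $t=0$, and all fibres $W_t^\pm$ are integral of dimension $n+c$.

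At a semistable point, $\theta$ lies in the span of the degrees of the non-vanishing generators. By the choice of $\theta$ these degrees span $\mathbb Q^n$, so the stabiliser is finite. Thus $W^\pm$ is a geometric quotient of the semistable locus. Let $q$ be a common multiple of the orders of the stabilisers. For $\lambda\in q\mathbb Z^n$, the functions of degree $\lambda$ form a line bundle $L_\lambda$ on $W^\pm$. For arbitrary $\lambda$ we regard $L_\lambda$ as a $\mathbb Q$-line bundle.

Points where none of the vectors $(z_{i0},\dots,z_{in})$ vanishes are semistable, and $G$ acts freely on them. Their image $\mathring W^\pm\subset W^\pm$ is a Zariski locally trivial bundle with fibre $U^\pm$ over
$$\Pi=(\mathbb P^n)^n.$$
Its complement has codimension at least $n+1$ in each $W_t^\pm$.

After replacing $\theta$ by a multiple, we can choose $b$ so that the line bundles $H=L_\theta\otimes x^*\mathcal O(b)$ have the following properties:

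- $H$ is very ample over $\mathbb A^1$ on both $W^+$ and $W^-$;
- $H^1(W^\pm,H)=0$;
- $\omega_{W_0}\otimes H$ is globally generated.

**Lemma 4.4.** *Let $X_0\subset W_0$ be the intersection of $c$ general members of $|H|$. Then $X_0$ is a stable $n$-fold with Gorenstein canonical singularities. It has smoothings $X^\pm\subset\mathring W^\pm_t$, obtained by lifting its equations to $W^\pm$.*

*Proof.* For dimension reasons $X_0$ lies in $\mathring W_0$, which has Gorenstein canonical singularities. By Bertini's theorem [KM98, Lemma 5.17], $X_0$ is integral and has singularities of the same kind. The bundle
$$\omega_{X_0}=(\omega_{W_0}\otimes H)|_{X_0}\otimes H^{c-1}$$
is ample.

By the vanishing of $H^1$, any sections of $H$ on $W_0\sqcup W_1^\pm$ lift to $W^\pm$. We lift the equations of $X_0$ so that on $W_1^\pm$ they define a smooth $n$-fold inside $\mathring W_1^\pm$. The set of $t$ for which the zero scheme is $n$-dimensional and contained in $\mathring W_t^\pm$ is open and contains $0$ and $1$. Over this set we obtain a flat projective family with Gorenstein fibres. Smoothness, integrality and ampleness of the canonical bundle are open conditions. So all three hold for general $t$. ∎

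### 4.4 The Milnor numbers

Let $\bar E_{\sigma,v}\subset W_t^\pm$ be the prime divisor obtained as the quotient of $E_{\sigma,v}\times\mathbb A^{n(n+1)}$. Near it, $y_{\sigma,v}^q$ is a section of $L_{-q\mu_{\sigma,v}}$ with divisor $q\bar E_{\sigma,v}$. Since $\bar E_{\sigma,v}$ lies over one point of $\mathbb P^1$, we get
$$\bar E_{\sigma,v}^{\,n}\cdot H^c=(-1)^d\big(L_{\mu_{\sigma,v}}^d\cdot L_\theta^c\big)_{\bar E_{\sigma,v}}.\tag{8}$$

**Lemma 4.5.** *We have*
$$s_n(X^+)-s_n(X^-)=\sum_{\sigma\in\mathcal T}\sum_v(-1)^{\dim\sigma}\,\bar E_{\sigma,v}^{\,n}\cdot H^c.$$

*Proof.* The quotient $T_U/T_U(-\log E)$ is the sum of the normal bundles of the components of $E$. Together with (7), this gives in $K(\mathring W_t^\pm)$
$$[T_{\mathring W_t^\pm}]=[T_\Pi]+d+[x^*\mathcal L]+\sum_{\sigma\in\mathcal T^\pm}\sum_v\big([\mathcal O(\bar E_{\sigma,v})]-1\big),$$
where $\mathcal L$ is a line bundle on $\mathbb P^1$. The normal bundle of $X^\pm$ is $H^{\oplus c}$. Writing $\xi_i$ for the hyperplane classes of $\Pi$, we obtain
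$$s_n(X^\pm)=\int_{X^\pm}\Big((n+1)\sum_i\xi_i^n-cH^n\Big)+\sum_{\sigma\in\mathcal T^\pm}\sum_v\bar E_{\sigma,v}^{\,n}\cdot H^c.$$
The integral involves only line bundles defined on the whole family. For both signs it equals the corresponding number on $X_0$, so it cancels in the difference. ∎

*Proof of Proposition 4.2.* For a positive multiple $a$ of $q$ and an integer $l$, let
$$p_{\sigma,v}(a,l)=\chi\big(\bar E_{\sigma,v},L_{a\mu_{\sigma,v}+l\theta}\big).$$
This is a polynomial in $a$ and $l$ of total degree at most $d+c$. By (8), its coefficient of $a^dl^c$ is
$$\frac{(-1)^d}{d!\,c!}\,\bar E_{\sigma,v}^{\,n}\cdot H^c.\tag{9}$$

Fix $a$ and let $l$ be large. By Serre's theorems, $p_{\sigma,v}(a,l)$ is the dimension of the part of degree $a\mu_{\sigma,v}+l\theta$ of $\mathbb C[C_{\sigma,v}(0)][z]$. By (6) this means
$$p_{\sigma,v}(a,l)=\sum_{\mu\in C_{\sigma,v}(a)}\dim\mathbb C[z]_{l\theta+\mu},$$
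where only finitely many terms are non-zero. Lemma 4.3 (2) now gives
$$\sum_{\sigma,v}(-1)^{\dim\sigma}p_{\sigma,v}(a,l)=(-1)^d\sum_{\mu\in a\Sigma^\circ\cap M}\ \prod_{i=1}^n\binom{l\theta_i+\mu_i+n}{n}.$$

Each product on the right is a polynomial in $l$ of degree $c$, with leading coefficient $\gamma=\prod_i(\theta_i^n/n!)$. The coefficient of $l^c$ on the right is therefore $(-1)^d\gamma\cdot\#(a\Sigma^\circ\cap M)$. Divide it by $a^d$ and let $a$ tend to infinity. Comparing with (9) and Lemma 4.5, we find
$$s_n(X^+)-s_n(X^-)=d!\,c!\,\gamma\operatorname{vol}(\Sigma^\circ)>0,\tag{10}$$
where the volume is normalised so that $M$ has covolume one. ∎

**Example 4.6.** For $n=3$, Lemma 4.3 (1) writes a hexagon both as a sum of two triangles and as a sum of three segments. The threefold $X_0$ has $c!\,\gamma$ singular points, each a cone over a sextic del Pezzo surface. The two Milnor fibres of this cone have Euler numbers $2$ and $0$. Since $s_3=c_1^3-3c_1c_2+3c_3$, each singular point contributes $6$ to the difference of Milnor numbers. This agrees with (10), because $2!\operatorname{vol}(\Sigma^\circ)=6$.

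### 4.5 Proof of Theorem 4.1

Proposition 3.2 gives (1)⇒(2). In fibre dimension $m$ the class $\kappa_P$ has degree zero, so an extension of it is a locally constant function. This gives (2)⇒(3), and (3)⇒(4) is clear.

For (4)⇒(1), let $\Omega=\bigoplus\Omega_m$ be the rational complex cobordism ring, graded by complex dimension. We use two classical facts [Sto68, Ch. VII]:

- Chern numbers identify the polynomials of degree $m$ with the dual space of $\Omega_m$.
- If $w_n\in\Omega_n$ satisfies $s_n(w_n)\ne0$ for each $n\geq1$, then $\Omega$ is the polynomial ring on the $w_n$.

Take for $w_1$ a curve of genus two and for $w_2$ a smooth quintic surface. Their Milnor numbers are $-2$ and $-105$. For $n\ge3$ take $w_n=[X^+]-[X^-]$ from Proposition 4.2.

A monomial divisible by some $w_n$ with $n\ge3$ is a linear combination of classes
$$[X^+\times Y]-[X^-\times Y],$$
where $Y$ is a point or a smooth variety with ample canonical bundle. Both products are smoothings of $X_0\times Y$, which is stable with Gorenstein canonical singularities. So a polynomial satisfying (4) vanishes on all these monomials. It is therefore determined by its values on the monomials $w_1^{m-2b}w_2^b$.

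The polynomials satisfying (4) thus form a space of dimension at most $\lfloor m/2\rfloor+1$. This space contains $\mathcal R_m$, so by Lemma 2.3 it equals $\mathcal R_m$. ∎

### 4.6 Consequences

**Corollary 4.7.** *Let $n\ge3$. If a linear combination of the numbers $\chi(\Omega_X^p)$ is constant on the smooth members of every connected component of the moduli space of stable $n$-folds, then it is a multiple of $\chi(\mathcal O_X)$. In particular, the Euler number does not have this property, and for even $n$ neither does the signature.*

*Proof.* The classes in $\Omega$ annihilated by the spaces $\mathcal R_m$ form an ideal $I$, because Hilbert polynomials are multiplicative. By Theorem 4.1 our combination vanishes on $I$.

The genus $\chi_t=\sum_p(-t)^p\chi(\Omega^p)$ is multiplicative. By Serre duality it is, in dimension $n$, a combination of the polynomials $(1+t)^{n-2j}t^j$. Its values at $t=0,1,-1$ are $\chi(\mathcal O)$, the Euler number and the signature.

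Consider the class in $\Omega_3$ with $c_3=2$ and the class in $\Omega_4$ with $c_2^2=1$ and $c_4=3$, all other Chern numbers being zero. Both lie in $I$. The first has $\chi_t=t(1+t)$. The second has signature $(3c_2^2+14c_4)/45=1$, so its genus is $t^2$ plus a multiple of $t(1+t)^2$.

Now multiply these classes by powers of $[\mathbb P^1]$ and of $[\mathbb P^1\times\mathbb P^1]-[\mathbb P^2]$, whose genera are $1+t$ and $t$. This shows that every $(1+t)^{n-2j}t^j$ with $j\ge1$ is the genus of an element of $I\cap\Omega_n$. So our combination depends only on the value at $t=0$. ∎

The failure is not confined to degree zero.

**Corollary 4.8.** *For $n\ge4$, $k\ge0$ and $P=c_1^kc_n$, the class $\kappa_P$ does not extend in dimension $n$.*

*Proof.* Let $X_0$ and $X^\pm$ be the threefolds of Proposition 4.2. The numbers $c_1^3$ and $c_1c_2$ lie in $\mathcal R_3$, so $c_3(X^+)\neq c_3(X^-)$. Let $Y\to S$ be the product of $n-4$ fixed curves of genus two and a smooth family of curves of large genus with $\kappa_k\ne0$. Then
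$$\kappa_P(X^\pm\times Y)=(-1)^{k+1}(-2)^{n-4}\,c_3(X^\pm)\,\kappa_k,$$
and these two classes differ. By homotopy invariance, any characteristic class takes the same value on both families as on $X_0\times Y$. ∎

**Remark 4.9.** Theorem 4.1 determines the extendable Chern numbers in each dimension, and the polynomials that extend in all dimensions at once. For a single dimension $n\ge3$ and positive degree, we have not decided whether some classes beyond those of Proposition 3.2 extend.
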